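# Computing All Polynomial Invariants of Recursive Affine Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the strongest algebraic invariant of an affine program with recursive procedures is computable. In particular, the Zariski closure of any context-free set of rational matrices is computable. The key fact is that Newton's iteration over Zariski-closed sets terminates after a number of steps that depends only on the dimension, although this domain has infinite chains. Our algorithm runs in triply exponential time. For finitely generated matrix monoids, where no elementary bound was known, it runs in doubly exponential time. Both bounds are matched by lower bounds on the size of the output. With quadratic assignments, even checking one given invariant of a recursive program is undecidable.

## 1. Introduction

Kühnrich, Schwoon, Srba and Kiefer [12] study interprocedural dataflow analysis over weight domains with infinite chains. Their semirings are totally ordered, and multiplication must preserve inequality. They show that $n+1$ Kleene steps on $n$ equations either reach the solution or prove that the iteration diverges. Nevatia and Basin [17] recently computed exact solutions over "pumping semirings", which informally are unable to count iterations.

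A central domain outside both classes is that of *all polynomial equalities*. Its weights are the Zariski-closed sets of $d\times d$ matrices, with $X\oplus Y=X\cup Y$ and $X\otimes Y=\overline{XY}$. It is noncommutative and noncancellative, and it has infinite chains and infinite antichains. Solving the dataflow equations over this domain amounts to finding all polynomial invariants of a recursive affine program.

### Best previous results

* **Bounded degree.** Müller-Olm and Seidl [16] compute the invariants of a recursive affine program up to any degree given in advance.
* **No recursion.** Hrushovski, Ouaknine, Pouly and Worrell [11] compute the Zariski closure of a finitely generated matrix monoid, and hence all invariants of a nonrecursive affine program. No elementary complexity bound was known [1, §8].
* **Groups.** The closure of a finitely generated matrix group is computable by Derksen, Jeandel and Koiran [7]. Nosan, Pouly, Schmitz, Shirmohammadi and Worrell [18] give a tenfold exponential time bound.
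* **Restricted recursion.** Let $\varphi:\Sigma^*\to M_d(\mathbb Q)$ be a morphism. Ait El Manssour, Naraghi, Shirmohammadi and Worrell [2] compute $\overline{\varphi(\mathcal L)}$ for one-counter languages $\mathcal L$, and prove this impossible for indexed languages. They leave open the context-free case and the problem for recursive affine programs, which goes back to [14, §8].

### New results

A *multilinear system* of dimension $n$ consists of finitely many constants, forming a set $C\subseteq\mathbb Q^n$, finitely many linear maps $\mathbb Q^n\to\mathbb Q^n$, and finitely many bilinear maps $\mathbb Q^n\times\mathbb Q^n\to\mathbb Q^n$. Its *reachable set* $R$ is the set of values of all terms built from these. Let $s\ge\max(2,n)$ be the bit size of the system.

Put $R_{-1}=\emptyset$. For $k\ge0$, define:

* $X_k$ is the set consisting of $I$, the linear operations, and the matrices $f(v,\cdot)$ and $f(\cdot,v)$ for all bilinear operations $f$ and all $v\in R_{k-1}$;
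* $S_k$ is the monoid generated by $X_k$;
* $R_k=S_kC$.

Thus $R_k$ is the set of values of terms of Strahler number at most $k$. It is the $k$-th *Newton approximant* in the sense of Esparza, Kiefer and Luttenberger [9].

To *compute* a closed set means to list rational polynomials whose common zero set it is. Generators of its whole vanishing ideal then follow by a standard radical computation.

**Theorem 1.** For every multilinear system of dimension $n$ and size $s$:

1. $\overline R=\overline{R_\kappa}$, where $\kappa=\kappa(n)=2^{O(n^2)}$ depends only on $n$.
2. The degree of $\overline R$, and the time needed to compute $\overline R$, are at most $s^{2^{2^{O(n^2)}}}$.
3. If there are no bilinear operations, both are at most $s^{2^{\mathrm{poly}(n)}}$.

In particular, the time is polynomial for each fixed $n$.

**Corollary 2.**

1. The Zariski closure of the set of reachable states at each location of a recursive affine program is computable in triply exponential time. Local variables, parameters and return values are allowed.
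2. Given a context-free grammar for $\mathcal L$ and a morphism $\varphi:\Sigma^*\to M_d(\mathbb Q)$, the set $\overline{\varphi(\mathcal L)}$ is computable in triply exponential time. It is also computable for multiple context-free languages.
3. The closure of a finitely generated submonoid of $M_d(\mathbb Q)$ is computable in doubly exponential time. For subgroups of $\mathrm{GL}_d(\mathbb Q)$, singly exponential time suffices.

The triple and double exponentials are unavoidable when equations are written as sums of monomials.

**Theorem 3.** Let $m\ge1$ and $K=2^m-1$. Each of the following exists and has a description of size polynomial in $m$.

1. A finitely generated matrix monoid such that every set of equations for its closure contains a polynomial with at least $2^K$ monomials.
2. A context-free set of matrices with the same property for $2^{2^K}$ monomials.
3. A multilinear system of dimension $2m$ with $\overline{R_{K-1}}\ne\overline R$.

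Without recursion, a *given* polynomial identity can be checked even for programs with polynomial assignments [15]. This fails with recursion.

**Theorem 4.** It is undecidable whether $y=0$ always holds at the exit of a given recursive program with nondeterministic branching, no guards, and assignments of degree at most two.

### Method

The monoids $S_k$ are generally not finitely generated, and their closures can form long chains. We attach to each of them some vector spaces and algebraic groups that can change only boundedly often. While these stay constant, every long path in a term can be shortened by inserting an element of the closure of an earlier monoid. This proves termination. An arithmetic version of the same shortening argument bounds the degree. The algorithm is then linear algebra.

The use of exterior powers and of groups attached to matrices of equal rank is classical in the theory of matrix semigroups [19]. It also underlies [1, 2, 5, 11], and Lemmas 8–10 are variants of arguments found there. Chain bounds for groups, and the use of Schreier's lemma with Masser's theorem, appear in [18] with much larger bounds. The linear algebra in Section 6 follows [16].

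## 2. Preliminaries

Throughout, $\mathrm{poly}(n)$ denotes a polynomial with absolute coefficients, which may change from line to line. An overline denotes Zariski closure in complex affine space. We often use that $F(\overline X\times\overline Y)\subseteq\overline{F(X\times Y)}$ for polynomial maps $F$.

**Degree.** For $X\subseteq\mathbb C^m$, let $\deg X$ be the sum of the degrees of the irreducible components of $\overline X$. The following facts are standard [10].

* **(D1)** $\deg(X\cup Y)\le\deg X+\deg Y$ and $\deg(X\times Y)=\deg X\deg Y$. For closed sets, $\deg(X\cap Y)\le\deg X\deg Y$.
* **(D2)** Linear maps do not increase degree. By passing to its graph, a polynomial map of degree at most $c$ into $\mathbb C^m$ multiplies degree by at most $c^m$. In particular, $\deg(XY)\le2^{n^2}\deg X\deg Y$ for sets of $n\times n$ matrices.
* **(D3)** $\overline X$ is the common zero set of polynomials of degree at most $\deg X$.

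**Height.** Let $a$ be a rational vector, matrix or tensor with least common denominator $q$. Put $h(a)=\log_2\max(q,\|qa\|_1)$, where $\|\cdot\|_1$ is the sum of the absolute values of the entries. Then $h(ab)\le h(a)+h(b)$, and likewise $h(f(v,\cdot))\le h(f)+h(v)$.

By Cramer's rule, the inverse of an invertible $n\times n$ matrix $a$ has height at most $\mathrm{poly}(n)(h(a)+1)$. Similarly, a matrix $a$ of rank $r\ge1$ has a *rank factorization* $a=PQ$, with $P$ of shape $n\times r$ and $Q$ of shape $r\times n$, whose factors obey this bound.

**Exterior powers.** The matrix $\Lambda^ra$ of $r\times r$ minors satisfies $\Lambda^r(ab)=\Lambda^ra\,\Lambda^rb$. It is nonzero exactly when $\operatorname{rk}a\ge r$, and it has rank one when $\operatorname{rk}a=r$.

**Algebraic groups.** We use four known facts.

* **(G1)** The closure in $\mathrm{GL}_r(\mathbb C)$ of a nonempty subsemigroup is a group.
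* **(G2)** Let $g\in\mathrm{GL}_r(\mathbb C)$ have eigenvalues $\alpha_1,\dots,\alpha_r$ and unipotent part $g_u$. The closed group $Z(g)$ generated by $g$ equals $TU$. Here $U=\{\exp(t\log g_u):t\in\mathbb C\}$, and $T$ is conjugate to the group of diagonal matrices whose entries satisfy all multiplicative relations among the $\alpha_i$. Call $g$ *neat* if the $\alpha_i$ generate a torsion-free group. In that case $T$ and $Z(g)$ are irreducible.
* **(G3)** A closed subgroup $G\le\mathrm{GL}_r(\mathbb C)$ with identity component $G^\circ$ has a finite subgroup $F$ with $G=FG^\circ$ [4, Lemme 5.11]. Every finite subgroup of $\mathrm{GL}_r(\mathbb C)$ has an abelian subgroup of index at most $(\sqrt{8r}+1)^{2r^2}$ (Jordan–Schur [6, §36]).
* **(G4)** Let $\mathbb K$ be a number field with $\omega$ roots of unity. Let $\eta$ be the least logarithmic Weil height of a nontorsion element of $\mathbb K^*$. If $\alpha_1,\dots,\alpha_r\in\mathbb K^*$ have Weil heights at most $H$, where $H\ge\eta$, then their lattice of multiplicative relations is generated by vectors with entries of absolute value at most $r^{r-1}\omega(H/\eta)^{r-1}$ (Masser [13]). Moreover, $1/\eta=O([\mathbb K:\mathbb Q]^2)$ (Dobrowolski [8]).

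The eigenvalues of a rational matrix of dimension at most $n$ generate a field of degree at most $n!$. For this field $\omega\le2(n!)^2$, because Euler's function at $\omega$ is at least $\sqrt{\omega/2}$.

## 3. Two bounds for groups

Let $r\le n$. A *rational group* is a closed subgroup of $\mathrm{GL}_r(\mathbb C)$ in which the rational matrices are dense.

**Lemma 5.** Every strictly increasing chain of rational groups has at most $c(n)=O(n^4\log(n+1))$ members.

*Proof.* Let $G$ be a rational group. Each of its components contains a rational matrix $g$. Let $\omega$ be the number of roots of unity in the splitting field of $g$. Then $g^\omega$ is neat, so $g^\omega\in G^\circ$ by (G2). Hence every element of $G/G^\circ$ has order at most $2(n!)^2$.

Take $F$ and its abelian subgroup $A$ from (G3). The finite group $A$ is diagonalizable, so it is generated by at most $n$ elements. Its image in $G/G^\circ$ therefore has order at most $(2(n!)^2)^n$. It follows that $|G/G^\circ|\le2^{O(n^2\log(n+1))}$.

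Along a chain, the dimension takes at most $n^2+1$ values. Members of equal dimension have the same identity component, so each strict inclusion between them at least doubles the number of components. ∎

**Lemma 6.** If $g\in\mathrm{GL}_r(\mathbb Q)$ is neat, then $\deg Z(g)\le(h(g)+2)^{\mathrm{poly}(n)}$.

*Proof.* The eigenvalues have Weil height $O(h(g)+1)$. Let $\rho$ be the rank of their relation lattice. By (G4) there are $\rho$ independent relations with entries bounded by $\mu=(h(g)+2)^{\mathrm{poly}(n)}$. They define a diagonal group of dimension $r-\rho=\dim T$, whose identity component is conjugate to $T$.

Thus, up to conjugation, $\overline T$ is a component of an intersection of at most $n$ binomial hypersurfaces in $\mathbb C^r$, each of degree at most $n\mu$. So $\deg T\le(n\mu)^n$. The group $U$ is the image of a line under a polynomial map of degree at most $n$. Apply (D2) to $U$ and then to $TU$. ∎

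**Lemma 7.** If a group $\Gamma\le\mathrm{GL}_r(\mathbb Q)$ is generated by matrices of height at most $b$, where $b\ge2$, then $\deg\Gamma\le b^{\mathrm{poly}(n)}$.

*Proof.* By Lemma 5, at most $c(n)$ of the generators already give the same closure, so assume there are at most $c(n)$. Let $\Delta$ be the product of the denominators of the generators and their inverses. Then $\log\Delta\le b\,\mathrm{poly}(n)$. By Chebyshev's estimate, there is an odd prime $p\le b\,\mathrm{poly}(n)$ that does not divide $\Delta$.

The kernel $\Gamma'$ of reduction modulo $p$ has index at most $p^{n^2}$ in $\Gamma$. By Schreier's lemma, it is generated by words of length at most $2p^{n^2}$ in the generators and their inverses. These words have height at most $b^{\mathrm{poly}(n)}$.

Every $g\in\Gamma'$ is neat. Indeed, $g=I+pa$ with $a$ a $p$-integral matrix. So the eigenvalues of $g$ lie in the group $1+p\mathcal O$, where $\mathcal O$ is the valuation ring of $\overline{\mathbb Q}_p$. This group is torsion-free, since a root of unity $\zeta\ne1$ satisfies $v_p(\zeta-1)\le1/(p-1)<1$.

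Start with $Y=\{I\}$. As long as some Schreier generator $g$ has $\overline{YZ(g)}\ne Y$, replace $Y$ by $\overline{YZ(g)}$. The set $Y$ stays closed and irreducible and grows strictly, so there are at most $n^2$ steps. At the end $Y=\overline{\Gamma'}$. Lemma 6 and (D2) give $\deg Y\le b^{\mathrm{poly}(n)}$. Finally, $\overline\Gamma$ is a union of at most $p^{n^2}$ translates of $Y$. ∎

## 4. Shortening matrix products

Let $S\subseteq M_n(\mathbb Q)$ be any monoid, and let $e\in S$ have rank $r\ge1$. Fix a rational rank factorization $e=PQ$ and put

$$\Gamma_e(S)=\{QaP:a\in S\}\cap\mathrm{GL}_r(\mathbb Q),\qquad B_e(S)=P\,\Gamma_e(S)\,Q.$$

Since $(QaP)(Qa'P)=Q(aea')P$, the set $\Gamma_e(S)$ is a semigroup. By (G1), its closure $G_e(S)$ in $\mathrm{GL}_r(\mathbb C)$ is either empty or a rational group. We have

$$B_e(S)\subseteq eSe\subseteq S,\qquad \overline{B_e(S)}=\overline{P\,G_e(S)\,Q}.\tag{1}$$

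**Lemma 8.** Let $x,y,z,e\in S$. Suppose that $x$, $z$, $e$, $xyz$, $xez$ and $zx$ all have rank $r\ge1$. Then $xyz=xtz$ for some $t\in\overline{B_e(S)}$.

*Proof.* Take rank factorizations $x=P_xQ_x$ and $z=P_zQ_z$. The hypotheses imply that the $r\times r$ matrices

$$\alpha=Q_xP,\qquad\beta=QP_z,\qquad\gamma=Q_zP_x,\qquad\mu=Q_xyP_z$$

are invertible. So $\Gamma_e(S)$ contains

$$g_1=Q(zx)P=\beta\gamma\alpha\quad\text{and}\quad g_2=Q(zxyzx)P=\beta\gamma\mu\gamma\alpha.$$

The group $G_e(S)$ therefore contains $g=g_1^{-1}g_2g_1^{-1}=\alpha^{-1}\mu\beta^{-1}$. For $t=PgQ$ we obtain $xtz=P_x\alpha g\beta Q_z=P_x\mu Q_z=xyz$. ∎

From now on, put

$$\ell=2^{n+2},\qquad L=2\ell^{\,n+1}.$$

**Lemma 9.** Suppose that $b_1,\dots,b_\ell\in S$ and their product all have rank $r\ge1$. Let $E\subseteq S$ be a set of matrices of rank $r$ such that $\Lambda^r(b_i\cdots b_j)\in\operatorname{span}\Lambda^rE$ for all $i\le j$. Then there are indices $i,j$ with $j\ge i+2$, an element $e\in E$, and $t\in\overline{B_e(S)}$ such that

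$$b_1\cdots b_\ell=b_1\cdots b_i\;t\;b_j\cdots b_\ell.$$

*Proof.* Let $m=\binom nr$, so that $3m+2\le\ell$. Write $\Lambda^rb_i=p_iq_i$, with a column $p_i$ and a row $q_i$ of length $m$. Since the whole product has rank $r$, every scalar $q_ip_{i+1}$ is nonzero.

The matrix $(q_{3u+1}p_{3v+2})_{0\le u,v\le m}$ has $m+1$ rows, rank at most $m$, and no zero on its diagonal. It is therefore not triangular, so $q_{3u+1}p_{3v+2}\ne0$ for some $u>v$. Put $i=3v+2$ and $j=3u+1$, so that $j\ge i+2$. Let

$$x=b_i,\qquad y=b_{i+1}\cdots b_{j-1},\qquad z=b_j.$$

Then $zx$ and $xyz$ have rank $r$. Since $\Lambda^rx\,\Lambda^ry\,\Lambda^rz\ne0$ and $\Lambda^ry\in\operatorname{span}\Lambda^rE$, some $e\in E$ satisfies $\Lambda^r(xez)\ne0$. Apply Lemma 8. ∎

**Lemma 10.** Every sequence of $L$ matrices in $M_n(\mathbb Q)$ contains $\ell$ consecutive blocks, each of length at least two, such that the product of each block has the same rank as the product of all $\ell$ blocks.

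*Proof.* Split the sequence into $\ell$ equal blocks. Each has rank at least that of the whole. If equality holds for all of them, we are done. Otherwise, pass to a block of strictly larger rank and repeat. The length allows $n+1$ such splittings, the last into blocks of length two. The rank cannot increase $n+1$ times. ∎

## 5. Newton's iteration terminates

We prove Theorem 1(1). The sequences $S_k$ and $R_k$ are increasing. They satisfy $S_kR_k\subseteq R_k\subseteq R$, and $f(R_k,R_k)\subseteq R_{k+1}$ for each bilinear operation $f$.

**Step 1: an interval on which the spans and groups are constant.** For $1\le r\le n$, put

$$J_r(k)=\operatorname{span}\{\Lambda^ra:a\in S_k,\ \operatorname{rk}a=r\}.$$

These spaces increase with $k$, and their dimensions sum to at most $\sum_r\binom nr^2\le4^n$. Define

$$M=(4^nc(n)+1)L,\qquad\kappa=(4^n+1)M=2^{O(n^2)}.$$

Divide $[0,\kappa]$ into $4^n+1$ intervals of length $M$. On one of them, say $[k_0,k_0+M]$, all the spaces $J_r$ are constant. For each $r$, choose a set $E_r\subseteq S_{k_0}$ of matrices of rank $r$ whose $r$-th exterior powers form a basis of $J_r(k_0)$. The union $E$ of these sets has at most $4^n$ elements.

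For each $e\in E$, the increasing sequence $(G_e(S_k))_{k\ge k_0}$ changes at most $c(n)$ times, by Lemma 5. Hence all these sequences are constant on some interval $[k,k+L]\subseteq[k_0,k_0+M]$. Fix this $k$ and put

$$B=\{I\}\cup\bigcup_{e\in E}B_e(S_k).$$

By (1), $B\subseteq S_k$, and $\overline{B_e(S_{k+L})}\subseteq\overline B$ for every $e\in E$.

**Step 2: long products can be shortened.** We claim:

> $(*)$ In any product $a_1\cdots a_L$ of elements of $S_{k+L}$, some factor of length at least two can be replaced by a single element of $\overline B$ without changing the product.

Take the blocks given by Lemma 10, and let $r$ be their common rank. If $r=0$, the first block is zero, and we replace the second block by $I$. If $r\ge1$, every product of consecutive blocks is an element of $S_{k+L}$ of rank $r$. Its exterior power lies in $J_r(k+L)=\operatorname{span}\Lambda^rE_r$. Lemma 9, applied to $S_{k+L}$ and $E_r$, proves the claim.

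**Step 3: terms can be made shallow.** Add every element of $B$ to the system as a new linear operation. Let $H_j$ be the set of values of terms of depth at most $j$ in this extended system, where constants have depth $0$. Since $B\subseteq S_k$, induction gives $H_j\subseteq R_{k+j}$. We show that

$$H_L\subseteq\overline{H_{L-1}}.\tag{2}$$

Consider an extended term of depth at most $L$, and argue by induction on its number of nodes. There is nothing to prove unless its depth is exactly $L$. In that case, reading along a longest path writes its value as $a_1\cdots a_Lc$ with $c\in C$. Each $a_i$ is a linear operation, or has the form $f(v,\cdot)$ or $f(\cdot,v)$ with $v\in H_{L-1}\subseteq R_{k+L-1}$. So every $a_i$ belongs to $S_{k+L}$.

By $(*)$, there are $i<j$ and $t\in\overline B$ such that the value equals $\Phi(t)$, where

$$\Phi(w)=a_1\cdots a_{i-1}\,w\,a_{j+1}\cdots a_Lc.$$

For every $b\in B$, the vector $\Phi(b)$ is the value of an extended term with fewer nodes and depth at most $L$. By induction, $\Phi(B)\subseteq\overline{H_{L-1}}$. Since $\Phi$ is linear, also $\Phi(t)\in\overline{H_{L-1}}$. This proves (2).

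Every operation maps arguments from $\overline{H_{L-1}}$ into $\overline{H_L}$. By (2), the set $\overline{H_{L-1}}$ is thus closed under all operations. It also contains $C$. Therefore

$$R\subseteq\overline{H_{L-1}}\subseteq\overline{R_\kappa}\subseteq\overline R.\qquad∎$$

## 6. Samples of small height

Call a subset $Y\subseteq X$ a *$D$-sample* of $X$ if every polynomial of degree at most $D$ that vanishes on $Y$ also vanishes on $X$. Equivalently, $\nu(Y)$ and $\nu(X)$ have the same span, where $\nu(x)$ is the vector of all monomials in $x$ of degree at most $D$.

Fix $\sigma=O(s)$, with $\sigma\ge2$, that bounds the number of constants and operations, their heights, and $h(I)$.

**Lemma 11.** Let $D\ge1$, $k\ge0$ and $N=(D+1)^{n^2}$. Both $S_k$ and $R_k$ have $D$-samples with at most $N$ elements, all of height at most $\sigma(3N)^{k+1}$. These samples can be computed in time polynomial in $s(3N)^{k+1}$.

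*Proof.* We use three observations.

First, Gaussian elimination on the vectors $\nu(y)$ prunes any finite $D$-sample to a subset of at most $N$ elements that is still a $D$-sample.

Second, $D$-samples are preserved by unions and by linear and bilinear images. For a bilinear map $F$, this holds because $p(F(u,v))$ has degree at most $\deg p$ in each of $u$ and $v$ separately.

Third, the spaces $\operatorname{span}\nu(X_k^j)$ increase with $j$, because $I\in X_k$. By the second observation, once two consecutive spaces agree, all later ones agree. So $X_k^N$ is a $D$-sample of $S_k$.

Now suppose we have a $D$-sample of $R_{k-1}$ with heights at most $\beta$, where $\beta\ge\sigma$. It yields a $D$-sample of $X_k$ with heights at most $\sigma+\beta$. Form the $N$-th power of this sample, pruning after each multiplication. The result is a $D$-sample of $S_k$. Apply it to $C$ and prune again to get a $D$-sample of $R_k$. All heights are at most $N(\sigma+\beta)+\sigma\le3N\beta$.

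Induction from $R_{-1}=\emptyset$ gives the height bound. Each stage performs polynomially many products and eliminations on rational data of size polynomial in $s(3N)^{k+1}$, which gives the time bound. ∎

## 7. The degree bound

The next proposition does not require finite generation.

**Proposition 12.** Let $S\subseteq M_n(\mathbb Q)$ be the monoid generated by a set $X$ containing $I$, and let $\delta,\lambda\ge2$. Suppose that $\deg X\le\delta$, and that for every $D\ge\delta$ the monoid $S$ has a $D$-sample with heights at most $D^\lambda$. Then

$$\deg S\le\delta^{\lambda^{\mathrm{poly}(n)}}.$$

*Proof.* **Step 1: one group.** We show that for every nonzero $e\in S$ and every $b\ge\max(\delta,h(e))$,

$$\deg B_e(S)\le b^{\lambda^{\mathrm{poly}(n)}}.\tag{3}$$

Take a rank factorization $e=PQ$ with heights at most $b\,\mathrm{poly}(n)$. We choose elements $g_1,g_2,\dots$ of $\Gamma_e(S)$ one at a time. Let $G_j$ be the closed group generated by $g_1,\dots,g_j$, and put $G_0=\emptyset$. We maintain a number $D_j\ge b$ that bounds $\deg G_j$ and the heights of $g_1,\dots,g_j$, starting with $D_0=b$.

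Suppose that $\Gamma_e(S)\not\subseteq G_j$. By (D3), some polynomial $p$ of degree at most $D_j$ vanishes on $G_j$ but not on all of $\Gamma_e(S)$. The polynomial

$$a\mapsto p(QaP)\det(QaP)$$

has degree at most $D_j+n$ and does not vanish identically on $S$. So it is nonzero at some $a\in S$ of height at most $(D_j+n)^\lambda$. Put $g_{j+1}=QaP$, which lies in $\Gamma_e(S)\setminus G_j$. By Lemma 7, we may take $D_{j+1}=D_j^{\lambda\,\mathrm{poly}(n)}$.

By Lemma 5, the process stops after at most $c(n)$ steps, and then $G_j=G_e(S)$. Together with (1) and (D2), this proves (3).

**Step 2: descending through the ranks.** For $r=n+1,n,\dots,1$, we construct a set $W_r$ such that

$$X\subseteq W_r\subseteq S\quad\text{and}\quad\{a\in S:\operatorname{rk}a\ge r\}\subseteq\overline{W_r}.\tag{4}$$

Start with $W_{n+1}=X$. Suppose that $W=W_{r+1}$ has been constructed, and let $D\ge\max(\delta,\deg W)$.

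We have no height bound for witnesses of low rank in general. However, we need only the elements of $S$ outside $\overline W$. These all have rank at most $r$, and lying outside $\overline W$ is an open condition, which samples can detect.

Let $Y$ be a $(D+n)$-sample of $S$ with heights at most $(D+n)^\lambda$. Choose $E\subseteq Y\setminus\overline W$ whose $r$-th exterior powers form a basis of $\operatorname{span}\Lambda^r(Y\setminus\overline W)$. Then $|E|\le4^n$, and every element of $E$ has rank exactly $r$. Moreover,

$$\Lambda^ra\in\operatorname{span}\Lambda^rE\qquad\text{for all }a\in S\setminus\overline W.\tag{5}$$

To see this, suppose that $a$ violates (5). Choose a linear form $\psi$ that vanishes on $\Lambda^rE$ but not at $\Lambda^ra$. By (D3), choose a polynomial $p$ of degree at most $D$ that vanishes on $W$ but not at $a$. Then $w\mapsto p(w)\psi(\Lambda^rw)$ has degree at most $D+n$ and vanishes on $Y$ but not at $a$. This contradicts the choice of $Y$.

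Now define

$$V=W\cup\bigcup_{e\in E}B_e(S),\qquad W_r=V^{2\ell}.$$

Since $I\in V$, the set $W_r$ contains all products of at most $2\ell$ elements of $V$. In particular $X\subseteq W_r\subseteq S$. To finish the proof of (4), we show by induction on $m$ that every product $a=w_1\cdots w_m$ of elements of $V$ with $\operatorname{rk}a\ge r$ lies in $\overline{W_r}$.

Let $m>2\ell$. We first find a factor of length at least two that can be replaced by some $t\in\overline V$ without changing $a$.

* If some factor of length at least two has its product in $\overline W$, take that product as $t$.
* Otherwise, every such factor has rank at most $r$, hence exactly $r$, and (5) applies to it. Apply Lemma 9 to the blocks $b_i=w_{2i-1}w_{2i}$ for $1\le i\le\ell$.

In either case $a=utv$, where $u$ and $v$ are the products of the remaining prefix and suffix. The set $O=\{w:\operatorname{rk}(uwv)\ge r\}$ is open and contains $t$, so $t\in\overline{V\cap O}$. For each $w\in V\cap O$, the product $uwv$ has fewer than $m$ factors and rank at least $r$. By induction it lies in $\overline{W_r}$. Hence $a=utv\in\overline{W_r}$, and (4) holds.

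By (3), (D1) and (D2),

$$\deg W_r\le\Bigl(2^{n^2}\bigl(D+4^n(D+n)^{\lambda^{\mathrm{poly}(n)}}\bigr)\Bigr)^{2\ell}\le D^{\lambda^{\mathrm{poly}(n)}}.$$

There are $n$ rounds, so $\deg W_1\le\delta^{\lambda^{\mathrm{poly}(n)}}$. Finally, (4) shows that $\overline S$ is either $\overline{W_1}$ or $\overline{W_1}\cup\{0\}$. ∎

### Proof of Theorem 1(2) and 1(3)

For $D\ge\sigma$ and $k\le\kappa$, Lemma 11 gives a $D$-sample of $S_k$ with heights at most $D^\lambda$, where

$$\lambda=1+(\kappa+1)(2n^2+2)=2^{O(n^2)}.$$

Put $\delta_k=\max(\sigma,\deg R_k)$, so that $\delta_{-1}=\sigma$. The set $X_k$ is a union of at most $2\sigma+1$ sets, each a point or a linear image of $R_{k-1}$. Hence $\deg X_k\le(2\sigma+1)\delta_{k-1}$. Similarly, $\deg R_k\le\sigma\deg S_k$. Proposition 12 now gives $\delta_k\le\delta_{k-1}^{\,2^{\mathrm{poly}(n)}}$, with a polynomial independent of $k\le\kappa$. Thus

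$$\deg R_k\le\sigma^{2^{(k+1)\mathrm{poly}(n)}}.\tag{6}$$

The algorithm is as follows.

1. Put $k=\kappa$, or $k=0$ if there are no bilinear operations. In either case $\overline{R_k}=\overline R$.
2. Let $D$ be the right-hand side of (6). Compute a $D$-sample $Y$ of $R_k$ by Lemma 11.
3. Output a basis of the space of rational polynomials of degree at most $D$ that vanish on $Y$.

By (D3), the common zero set of the output is $\overline R$. The running time is polynomial in $s\,(3(D+1)^{n^2})^{k+1}$. For $k=\kappa$ this is $s^{2^{2^{O(n^2)}}}$, and for $k=0$ it is $s^{2^{\mathrm{poly}(n)}}$. ∎

## 8. Programs, grammars and pushdown systems

We now prove Corollary 2.

**Several sorts and affine operations.** Consider a system with sorts $\mathbb Q^{n_1},\dots,\mathbb Q^{n_q}$, whose operations have arity at most two and are affine in each argument. Put $n=\sum_i(n_i+1)$. Encode a value $v$ of sort $i$ by the vector $\iota_i(v)\in\mathbb Q^n$ that has $(1,v)$ in block $i$ and zeros elsewhere.

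Homogenize each operation, letting it read only the blocks of its argument sorts. This gives a multilinear system in which ill-sorted terms evaluate to $0$. The images of the maps $\iota_i$ are pairwise disjoint closed sets that avoid $0$. So the closure of the reachable set of sort $i$ is $\iota_i^{-1}(\overline R)$, and Theorem 1 computes it.

**Recursive affine programs.** Each procedure is a finite control-flow graph with nondeterministic branching. A state $x\in\mathbb Q^d$ holds the constant $1$, the global variables and the current local variables. An edge is either an assignment $x\mapsto Ax$ or a call. At a call, the callee starts in state $K_0x$. If it exits in state $x'$, the caller resumes in state $K_1x+K_2x'$. The matrices $K_0,K_1,K_2$ express parameter passing, return values and the restoration of local variables.

For each location $u$, introduce a sort $T_u\subseteq M_d(\mathbb Q)$ for the effects of executions from the procedure's entry to $u$ in which all calls have returned. Introduce also a sort $\Sigma_u\subseteq\mathbb Q^d$ for the reachable states. These are the least sets satisfying the following rules.

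* $I\in T_{\mathrm{entry}(p)}$ for every procedure $p$, and the initial state lies in $\Sigma_{\mathrm{entry}(\mathrm{main})}$.
* For an assignment edge $u\to v$ and $M\in T_u$, we have $AM\in T_v$.
* For an edge $u\to v$ calling $p$, with $M\in T_u$ and $M'\in T_{\mathrm{exit}(p)}$, we have $(K_1+K_2M'K_0)M\in T_v$.
* For such a call edge and $x\in\Sigma_u$, we have $K_0x\in\Sigma_{\mathrm{entry}(p)}$.
* For a location $u$ of $p$, with $M\in T_u$ and $x\in\Sigma_{\mathrm{entry}(p)}$, we have $Mx\in\Sigma_u$.

All rules are affine in each argument, and the system has polynomial size. This proves Corollary 2(1). Unknown inputs and assignments $x:=\,?$ can be replaced by $x:=0$ followed by an increment loop, since $\mathbb N$ is Zariski dense in $\mathbb C$.

**Grammars.** Put a context-free grammar in binary normal form, and use one sort $M_d(\mathbb Q)$ for each nonterminal. A rule $X\to YZ$ becomes matrix multiplication. The resulting system has polynomial size.

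A multiple context-free grammar can be assumed nondeleting, so that each rule uses every component of every argument exactly once [20]. Represent a tuple $(w_1,\dots,w_j)$ by the tensor product of $\varphi(w_1),\dots,\varphi(w_j)$. The result of a rule is linear in each individual matrix, so it is a multilinear function of the argument tensors. Operations of higher arity reduce to binary ones by introducing auxiliary sorts for tensor products. This proves Corollary 2(2).

**Monoids and groups.** A finitely generated monoid is the reachable set of the system with constant $I$ and one left multiplication for each generator. Theorem 1(3) applies. For a group, include the inverses of the generators and run the same algorithm with $k=0$ and the degree bound $D=s^{\mathrm{poly}(d)}$ from Lemma 7. This proves Corollary 2(3). ∎

**Weighted pushdown systems.** Consider the semiring of closed matrix sets from the introduction, with finite sets of rational matrices as rule weights. The equations of [12] for the variables $[pXq]$ form a context-free grammar, so Corollary 2(2) computes their exact solution, even when Kleene's iteration diverges. The Kleene iterates are finite sets whose union is dense in the solution. Hence a variable is a *witness component* in the sense of [12] exactly when its solution is infinite. This can be decided from the computed equations.

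## 9. Lower bounds

We prove Theorem 3. Encode $k\in\{0,\dots,K\}$ by the $m$-element set

$$[k]=\{(j,\mathrm{bit}_j(k)):1\le j\le m\}\subseteq\{1,\dots,m\}\times\{0,1\},$$

where bit $1$ is the least significant. For $1\le i\le m$, let $A_i$ be the $2m\times2m$ matrix of the partial injection

$$(j,1)\mapsto(j,0)\ \ (j<i),\qquad(i,0)\mapsto(i,1),\qquad(j,\beta)\mapsto(j,\beta)\ \ (j>i).$$

This injection is defined on all of $[k]$ exactly when $i$ is the position of the lowest zero bit of $k$. In that case it maps $[k]$ onto $[k+1]$.

For $\beta\in\{0,1\}$, put $U_\beta=\begin{pmatrix}2&\beta\\0&1\end{pmatrix}$. The products of exactly $j$ such matrices form the set

$$\mathcal U_j=\left\{\begin{pmatrix}2^j&t\\0&1\end{pmatrix}:t=0,\dots,2^j-1\right\}.$$

**Observation.** Let $Z$ be a set of block-diagonal matrices whose first block takes finitely many values. Suppose that for one value $\Pi$ of the first block, the set of second blocks is exactly $\mathcal U_j$. Then every set of equations for $\overline Z$ contains a polynomial with at least $2^j$ monomials.

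Indeed, fix the first block to $\Pi$ and fix all entries of the second block except $t$. This line meets $\overline Z$ exactly at $t=0,\dots,2^j-1$. So some equation restricts to a nonzero polynomial in $t$ with at least $2^j-1$ positive roots. By Descartes' rule of signs, the restriction has at least $2^j$ monomials. Substituting constants for variables cannot increase the number of monomials.

**(1)** Take the monoid generated by all matrices $\operatorname{diag}(A_i,U_\beta)$. Its first blocks are partial injections, of which there are finitely many. Let $\Pi$ be the product of the $K$ increments that lead from $[0]$ to $[K]$. A word with first block $\Pi$ must carry all of $[0]$ to $[K]$, so it consists of exactly these $K$ increments. The bits $\beta$ are arbitrary. Apply the observation with $j=K$.

**(2)** Let $P_J$ be the diagonal projection onto a set $J$ of coordinates. Take the grammar

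$$X\to a_iXXb_i\quad(1\le i\le m),\qquad X\to c_0\mid c_1,$$

with

$$\varphi(a_i)=\operatorname{diag}(A_i,I_2),\qquad\varphi(b_i)=\operatorname{diag}(A_i^{\mathsf T},I_2),\qquad\varphi(c_\beta)=\operatorname{diag}(P_{[0]},U_\beta).$$

We have $A_iP_JP_{J'}A_i^{\mathsf T}=P_{A_i(J\cap J')}$. So every derivation tree has first block $P_J$ for some $J$ with $|J|\le m$. At an inner node, equality requires that both children have the same set of size $m$ and that $A_i$ is defined on all of it.

By induction, $|J|=m$ holds exactly for complete binary trees that use the correct increment at each level. For such a tree of depth $k$, we have $J=[k]$. Trees with first block $P_{[K]}$ therefore have exactly $2^K$ leaves, which may be labelled arbitrarily. Apply the observation with $j=2^K$.

**(3)** On $\mathbb Q^{2m}$, take the indicator vector of $[0]$ as the only constant. Take the operations $f_i(u,v)=A_i(u\odot v)$, where $\odot$ is the coordinatewise product. The set $R$ is finite, so it and all its subsets are closed. As in (2), for $k\ge1$ the indicator of $[k]$ is reachable and can be produced only from two copies of the indicator of $[k-1]$. By induction, it does not belong to $R_{k-1}$. Take $k=K$. ∎

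## 10. Quadratic assignments

We prove Theorem 4 by reduction from the halting problem for deterministic two-counter machines started with zero counters. The program has global variables $c_1,c_2,e,k$, initially $0$, and $y$, initially $1$. For each machine state $q$ there is a procedure $P_q$, and the main program calls the procedure of the initial state.

* If $q$ is halting, then $P_q$ returns immediately.
* If $q$ says "increment $c$ and go to $q'$", its body is
 $$c:=c+1;\quad\text{call }P_{q'};\quad k:=k+1;\quad y:=y\,(e-k).$$
* If $q$ says "if $c=0$ go to $q'$, else decrement $c$ and go to $q''$", its body chooses nondeterministically between
 $$e:=e+c;\quad c:=0;\quad\text{call }P_{q'}$$
 and
 $$y:=y\,c;\quad c:=c-1;\quad\text{call }P_{q''}.$$

Consider a terminating execution. If it ever decrements a zero counter, then $y$ becomes $0$ and stays $0$. This device is familiar from [3, 11].

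Otherwise, the counters stay nonnegative, and $y\ne0$ when the halting state is reached. Let $N$ be the number of increments performed. At that point $0\le e\le N$, and $e=0$ exactly when every guess that a counter was zero was correct. As the stack unwinds, $y$ is multiplied by

$$\prod_{k=1}^N(e-k),$$

which is nonzero exactly when $e=0$.

Thus some execution exits with $y\ne0$ if and only if the machine halts. ∎

## References

1. R. Ait El Manssour, R. Guttenberg, N. Lhote, M. Shirmohammadi, J. Worrell. Revisiting finiteness of matrix monoids. ICALP 2026; arXiv:2611.26143.
2. R. Ait El Manssour, M. Naraghi, M. Shirmohammadi, J. Worrell. Algebraic closure of matrix sets recognized by 1-VASS. SODA 2026; arXiv:2507.09373.
3. M. Benedikt, T. Duff, A. Sharad, J. Worrell. Polynomial automata: zeroness and applications. LICS 2017.
4. A. Borel, J.-P. Serre. Théorèmes de finitude en cohomologie galoisienne. *Comment. Math. Helv.* 39, 1964.
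5. G. Bumpus, C. Haase, S. Kiefer, P.-I. Stoienescu, J. Tanner. On the size of finite rational matrix semigroups. ICALP 2020.
6. C. Curtis, I. Reiner. *Representation Theory of Finite Groups and Associative Algebras.* Interscience, 1962.
7. H. Derksen, E. Jeandel, P. Koiran. Quantum automata and algebraic groups. *J. Symbolic Comput.* 39, 2005.
8. E. Dobrowolski. On a question of Lehmer and the number of irreducible factors of a polynomial. *Acta Arith.* 34, 1979.
9. J. Esparza, S. Kiefer, M. Luttenberger. Newtonian program analysis. *J. ACM* 57(6), 2010.
10. J. Heintz. Definability and fast quantifier elimination in algebraically closed fields. *Theoret. Comput. Sci.* 24, 1983.
11. E. Hrushovski, J. Ouaknine, A. Pouly, J. Worrell. On strongest algebraic program invariants. *J. ACM* 70(5), 2023.
12. M. Kühnrich, S. Schwoon, J. Srba, S. Kiefer. Interprocedural dataflow analysis over weight domains with infinite descending chains. FoSSaCS 2009.
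13. D. Masser. Linear relations on algebraic groups. In *New Advances in Transcendence Theory*, Cambridge University Press, 1988.
14. M. Müller-Olm, M. Petter, H. Seidl. Interprocedurally analyzing polynomial identities. STACS 2006.
15. M. Müller-Olm, H. Seidl. Polynomial constants are decidable. SAS 2002.
16. M. Müller-Olm, H. Seidl. Precise interprocedural analysis through linear algebra. POPL 2004.
17. D. Nevatia, D. Basin. Quantitative verification of infinite-state networks. arXiv:2610.11991.
18. K. Nosan, A. Pouly, S. Schmitz, M. Shirmohammadi, J. Worrell. On the computation of the Zariski closure of finitely generated groups of matrices. ISSAC 2022; corrected version arXiv:2106.01853.
19. J. Okniński. *Semigroups of Matrices.* World Scientific, 1998.
20. H. Seki, T. Matsumura, M. Fujii, T. Kasami. On multiple context-free grammars. *Theoret. Comput. Sci.* 88, 1991.
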